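\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\aA}{\mathcal A}
\newcommand{\lL}{\mathcal L}
\newcommand{\nN}{\mathcal N}
\newcommand{\pP}{\mathcal P}
\newcommand{\rR}{\mathcal R}
\newcommand{\tT}{\mathcal T}
\newcommand{\ww}{\mathfrak w}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}

\title[An open set with nontrivial centralizers]{An open set of smooth diffeomorphisms with nontrivial centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth diffeomorphism $f$ of the three-torus, commuting with a free involution, such that every smooth diffeomorphism close enough to $f$ is smoothly conjugate to $f$. Hence the diffeomorphisms that commute only with their own powers are not dense in $\Diff(T^3)$. This answers Smale's twelfth problem in the negative for the $C^\infty$ topology.
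\end{abstract}

\tableofcontents

\section{Introduction}

The centralizer of a diffeomorphism $f$ of a closed manifold is the group of diffeomorphisms commuting with $f$. It contains the powers of $f$, and it is called trivial if it contains nothing else. Smale asked whether every diffeomorphism can be approximated by one with trivial centralizer. We show that in the smooth category there are symmetries which no small perturbation destroys.

Let $\Diff(M)$ be the group of $C^\infty$ diffeomorphisms of $M$, with the $C^\infty$ topology.

\begin{theorem}\label{thm:main}
There exist $f\in\Diff(T^3)$, commuting with a smooth involution without fixed points, and a neighborhood $\mathcal U$ of $f$, such that every element of $\mathcal U$ equals $hfh^{-1}$ for some $h\in\Diff(T^3)$.
\end{theorem}

Such an $f$ has no periodic points. Indeed, by the Kupka--Smale theorem it has at most countably many, so only countably many eigenvalues occur at periodic points of elements of $\mathcal U$; but such eigenvalues can be varied continuously. In particular, the involution is not a power of $f$.

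\begin{corollary}\label{cor}
There is a nonempty open subset of $\Diff(T^3)$ all of whose elements have a centralizer containing $\ZZ\times\ZZ/2$. The diffeomorphisms with trivial centralizer are neither dense nor residual in $\Diff(T^3)$.
\end{corollary}

The question goes back to \cite{S1} and is the twelfth problem in \cite{S2}. It is the case $\Gamma=\{1\}$ of Problem B in the paper \cite{M} of Mundet i Riera, which proves that generic $\Gamma$-invariant gradient fields have only the obvious automorphisms.

The earlier results point to a positive answer. Kopell \cite{K} obtained it for the circle. Under hyperbolicity assumptions there are theorems of Anderson \cite{A}, Palis and Yoccoz \cite{PY1,PY2}, Fisher \cite{F}, and Rocha and Varandas \cite{RV}. Bonatti, Crovisier and Wilkinson \cite{BCW} proved that a generic $C^1$ diffeomorphism of any closed connected manifold has trivial centralizer. With Vago \cite{BCVW} they found $C^1$ open sets in which nontrivial centralizers are dense, though meager.

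Our conjugacies lose derivatives, so we obtain no statement on $C^r$ centralizers of $C^r$ maps for finite $r$. Nor do we treat the analogous question for vector fields, Problem A in \cite{M}.

\subsection{Main ideas of the proof}
Suppose that a diffeomorphism slowly advances a circle coordinate, the clock, and meanwhile applies the letters of a word of diffeomorphisms. Its renormalization, the return map after one turn of the clock, is the value of the word. We build a sequence $f_0,f_1,\dots$ in which two renormalizations take $f_n$ almost exactly to $f_{n+1}$. The map $f_n$ carries a tape of symbols, and the tape determines a word which prints $f_{n+1}$, tape included. We then show that renormalization shrinks every perturbation, modulo conjugacy, faster than any power of the change of scale.

High frequency perturbations shrink because the word creates the fine structure of $f_{n+1}$ while stretching space much less than that structure suggests (Section \ref{s:high}). Low frequency perturbations disappear in three stages. Each piece of $f_{n+1}$ is printed using high frequencies in only two of the three variables, so it is printed with an error of a special form. Next, errors of this form either act as a conjugacy, or affect all occurrences of a letter in the same way (Section \ref{s:linear}). Finally, the words are designed to cancel such systematic errors (Section \ref{s:correct}). The last stage needs letters which do not preserve volume.

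Several ideas are borrowed. The renormalization is essentially that of Berger, Gourmelon and Helfter \cite{BGH}, who realize every diffeomorphism of $T^d$, $d\geq2$, isotopic to the identity as a renormalization of a map close to the identity. Error correction by self-simulation comes from G\'acs \cite{G}; see also Durand, Romashchenko and Shen \cite{DRS}. Cancelling systematic errors by averaging is familiar in quantum control \cite{SCHL,BG}. Computing with words in simple groups is due to Maurer and Rhodes \cite{MR} and Barrington \cite{B}.

Section \ref{s:words} fixes the language, Section \ref{s:ren} studies renormalization, and Section \ref{s:maps} constructs the $f_n$. Theorem \ref{thm:main} is proved in Section \ref{s:proof}. The appendices contain a postponed proof and a glossary.

\section{Words and approximation}\label{s:words}

\subsection{Conventions}
We take $T^3=\RR^3/\Lambda$ with $\Lambda=2\ZZ\times\ZZ^2$. The involution will be the translation by $(1,0,0)$. Maps of tori are represented by lifts, and a vector also denotes the translation it defines. We write $E(s)=e^{2\pi is}$, $b^*u=(Db)^{-1}(u\circ b)$, and $\|\cdot\|_s$ for the $C^s$ norm. Fixed cutoff functions are given by explicit formulas in $e^{-1/s}$, so they are of Gevrey class $2$.

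Most objects depend on a large power of two $K$. Estimates are for $K\to\infty$ and are uniform in all other parameters. A constant $C$ depends neither on $K$ nor on the order $s$ of differentiation, while $C_s$ may depend on $s$. Put $\lambda=K^\epsilon$. The notation $\lambda^{O(1)}$ stands for a power whose exponent \emph{does not depend on $\epsilon$}. Finitely many such exponents occur, and we fix a rational $\epsilon>0$ so small that all these powers are less than $K^{1/10}$.

A function or vector field $u$
\begin{itemize}
\item is \emph{negligible} if $\|u\|_s=O(K^{-A})$ for all $s,A$;
\item is \emph{mild} if $\|u\|_s\leq K^{o(1)}$ for each $s$;
\item has \emph{frequency $\leq R$} if $\|u\|_s\leq C_sK^CR^s$ for all $s$.
\end{itemize}
The sign $\approx$ means that the difference is negligible. A diffeomorphism $b$ is mild if $b^{\pm1}-\Id$ are. Pulling back by mild maps preserves frequency bounds. If $u$ is periodic of frequency $\leq R$, its Fourier modes with $|k|>K^\alpha R$ have negligible sum, for any fixed $\alpha>0$. We often let a parameter tend to its limit \emph{slowly} as $K\to\infty$; this refers to the usual diagonal argument.

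A \emph{word} is a sequence $w=a_{m-1}\cdots a_0$ of diffeomorphisms. Its \emph{prefixes} are the compositions $b_i=a_{i-1}\cdots a_0$, and its \emph{value} is $b_m$. It \emph{spells} $g$ if $b_m\approx g$. It is \emph{short} if $m\leq\lambda^{O(1)}$, and \emph{mild} if its prefixes are. All our words have length at most $K^C$, and each $C^s$ norm of their prefixes and of the inverses is bounded by a power of $K$. So negligible changes in the letters cause negligible changes in the prefixes.

\begin{lemma}\label{lem:product}
Let $\|W_i\|_s\leq C_s\eta_iR^s$ for $i=1,\dots,m$, where $1\leq R\leq K^C$ and $R\sum\eta_i\leq K^{-\alpha}$ for a fixed $\alpha>0$. Let $\pP(W)$ be $\sum W_i$ or, if $m$ is fixed, a Lie polynomial of fixed degree with bounded coefficients. Then $\exp\pP(W)$ is spelled by a word in flows $\exp(cW_i)$, $|c|\leq K^{o(1)}$, in which each $W_i$ occurs at most $K^{o(1)}$ times. One formula serves for all fields obeying the given bounds.
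\end{lemma}
\begin{proof}
For each $p$ there is a formula using each $W_i$ at most $C_p$ times which is exact modulo brackets of length $p$. For sums this is Suzuki's formula \cite{Su}. For Lie polynomials it holds because the free nilpotent Lie group is generated by the one-parameter groups of its generators, boundedly on compact sets. By Taylor's formula the error in $C^s$ is at most $C_{p,s}K^{-\alpha p}R^s$. Let $p\to\infty$ slowly.
\end{proof}

\subsection{The alphabet}
Let $P_i$ be the group generated by the flows on $\RR^3$ of $\partial_i$, $\cos(2\pi x_i)\partial_i$ and $\sin(2\pi x_i)\partial_i$. It is the universal cover of $\mathrm{PSL}_2(\RR)$. Let $P_i'$ be the commutator subgroup of the preimage of the simple group $\mathrm{PSL}_2(\RR\cap\overline{\mathbb Q})$. It is dense and perfect, and its proper normal subgroups are central.

Fix a finite set $\aA$, closed under inversion, consisting of the identity, the shears
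$$\sigma_{ij}^{\pm1}=\exp(\pm\cos(2\pi x_i)\partial_j),\qquad i\neq j,$$
and, for each $i$, commutators of elements of $P_i'$ generating a dense subgroup of $P_i$. Note that $\sigma_{ij}$ is the commutator of a half translation and $\sigma_{ij}^{1/2}$. So every letter is a commutator, and we fix expressions
\begin{equation}\label{eq:comm}
a=g_{2,a}^{-1}\,g_{1,a}^{-1}\,g_{2,a}\,g_{1,a},\qquad g_{\nu,a}\in\textstyle\bigcup_iP_i'\cup\{\sigma_{ij}^{\pm1/2}\}.
\end{equation}
Call a diffeomorphism \emph{accessible} if it is spelled by a mild word in $\aA$ of length $K^{o(1)}$.

\begin{lemma}\label{lem:access}
If $V$ is mild and $\ZZ^3$-periodic, and $\|V\|_1\leq C$, then $\exp V$ is accessible.
\end{lemma}
\begin{proof}
Bounded families in $P_i$ are accessible by the Solovay--Kitaev argument \cite{DN}. If words of length $l$ approximate a fixed ball to within a small $\delta$, then words of length $5l$ do so to within $C\delta^{3/2}$, since the remainder is a commutator of elements of size $O(\sqrt\delta)$. After $O(\log\log K)$ rounds the error is negligible. Every prefix is a product of $O(\log\log K)$ elements of a compact set, hence mild.

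Call a field \emph{spanned} if, up to a negligible error, it is a combination of $K^{o(1)}$ fields $b^*\partial_j$, with $b$ accessible and coefficients at most $K^{o(1)}$. This property survives pullback by accessible maps. It survives taking a Fourier mode, which is done by averaging over a grid of translations. It also survives brackets, because $[b^*\partial_j,W]$ is approximated by finite differences, of slowly increasing order, of $\exp(sb^*\partial_j)^*W$.

Using $\sigma_{ij}$ and $P_i$ we see that all fields $E(\pm x_i)\partial_j$ are spanned. For $1\leq n\leq K^{o(1)}$, the element of $P_i$ acting on $E(x_i)$ by $\zeta\mapsto(\zeta-r)/(1-r\zeta)$, $r=1-1/2n$, is accessible, and the $n$-th Taylor coefficient of this function is at least $1/Cn$. So $E(\pm nx_i)\partial_j$ is spanned for $j\neq i$. Now
\begin{equation}\label{eq:bracket}
[E(k\cdot x)u,E(l\cdot x)v]=2\pi i\,E((k+l)\cdot x)\big((l\cdot u)v-(k\cdot v)u\big),
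\end{equation}
and the last factor, as a linear function of $v$, has determinant $(l\cdot u)^2((l-k)\cdot u)$. Hence all directions are obtained at the frequencies $\pm nx_i\pm x_j$. Moreover, if all directions are obtained at $k$ and at $l\neq k,0$, then they are obtained at $k+l$. A bounded number of brackets thus gives every mode with $|k|\leq K^{o(1)}$, and $V$ is spanned. Apply Lemma \ref{lem:product} to $V/m$ with $m=\lceil K^\alpha\rceil$, repeat the word $m$ times, and let $\alpha\to0$ slowly.
\end{proof}

\section{Words that correct their own errors}\label{s:correct}

An \emph{error} is a tuple $e=(e_a)_{a\in\aA}$ of vector fields. No relation between $e_a$ and $e_{a^{-1}}$ is assumed. If each letter $a$ is replaced by $a\exp(se_a)$, the value $g$ of a word $w$ becomes $g\exp(s\Delta_w)+O(s^2)$, where
$$\Delta_w=\Delta_w(e)=\sum_ib_i^*e_{a_i}$$
is the \emph{response} of $w$. A field $v-g^*v$ is a \emph{coboundary} of $g$. It is the variation of $g$ under conjugation. The error $e_a=v-a^*v$ has response $v-g^*v$.

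\begin{lemma}\label{lem:correct}
Let $R=K^\alpha$, with $0<\alpha\leq1$ fixed. There are mild words $\hat a$ spelling the letters $a\in\aA$, all of the same length $\ell\leq R^{C}$, with the following property. If $e$ consists of $\Lambda$-periodic trigonometric polynomials of degree $\leq R$, and $\|e\|_0\leq1$, then
$$\Delta_{\hat a}(e)\approx v-a^*v\qquad\text{for all }a\in\aA,$$
where $v$ is $\Lambda$-periodic and $\|v\|_s\leq C_sR^C\|e\|_{s+1}$. The exponent $C$ does not depend on $\alpha$.
\end{lemma}
\begin{proof}
Put $n=\lceil R^2\rceil$ and $T_n=\frac2n\{0,\dots,n-1\}^3$. All responses below have frequency $\leq R$. For such fields $\sum_{\theta\in T_n}\theta^*u\approx n^3\bar u$, where $\bar u$ is the mean of $u$.

Let $\mathsf C(g)$ be the mean of $(Dg)^{-1}$. Suppose that $g$ moves $x_i$ by an element $m$ of $P_i$ with $1/m'=\cosh s+\sinh s\cos2\pi x_i$, and adds multiples of $\sin2\pi x_i$ to the other coordinates. Then $\mathsf C(g)=\Id+z\otimes dx_i$, and every vector $z$ with $z_i>0$ occurs. This has two consequences.

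(i) Every bounded matrix is a sum of boundedly many matrices $\pm\mathsf C(g)$, with $g$ accessible.

(ii) There is a set $\mathcal K$ of six fixed accessible maps with $\sum_{g\in\mathcal K}\mathsf C(g)=-8\Id$. To see this, take $g$ with $i=1$, $z=(1,\pm3,0)$, and $g'$ with $i=2$, $z=(\mp3,1,0)$. Integrating first in $x_1$ gives $\mathsf C(gg')=\mathsf C(g')\mathsf C(g)$. The sum over both signs is $\operatorname{diag}(-14,4,2)$. Now add over the cyclic permutations of the coordinates.

\emph{Step 1: inverses.} Add to the alphabet the elements of $\mathcal K$, the translations $\frac2n\partial_i$, and their inverses. Each new letter stands for a word from Lemma \ref{lem:access}, and its error is the response of that word. Put $u=\sum_a(e_a+a^*e_{a^{-1}})$.

Consider the graph having, for each $\theta\in T_n$ and each letter $a$, $j$ edges $\theta\to a\theta$ labelled $a$ and $j$ edges back labelled $a^{-1}$. It is connected and balanced. An Euler circuit based at the identity is a mild word $W_j$ spelling $\Id$, with response $\approx jn^3\bar u$. Take $j=8n^3$ and insert a copy of $W_1$ at each vertex $g\theta$, $g\in\mathcal K$. This adds $n^6\sum\mathsf C(g)\bar u$, so the total response is negligible by (ii).

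The circuit may start with any letter $a$. The rest of it is then a word which inverts $a$ together with its error. From now on inverses are formed with these words. Call a word spelling $\Id$ a \emph{relator}. If $W$ is a relator, then $b^{-1}W^jb$ is a relator with response $\approx jb^*\Delta_W$, for $j\in\ZZ$. Inserting a relator at the start of a word adds its response to that of the word.

\emph{Step 2: translations.} Spell each bounded translation $\theta$ by Lemma \ref{lem:access}, and call the response $e_\theta$. Since $n^3$ and $(n+1)^3$ are coprime, there are integers $n_\beta=O(n^3)$, $\beta\in T_n\cup T_{n+1}$, such that
$$\sum n_\beta=1,\qquad\sum n_\beta\,\beta^*u\approx\bar u.$$
So the mean of the response of a relator is again such a response. By (i), a constant response of a relator can then be multiplied by any bounded matrix.

Put $v=\sum n_\beta e_\beta$. The commutator of $\theta$ and $\beta$ has response $\theta^*e_\beta+e_\theta-\beta^*e_\theta-e_\beta$. Summing with weights $n_\beta$ gives a relator with response $e_\theta-(v-\theta^*v)-\bar e_\theta$. Subtract the coboundary of $v$ from $e$, which does not affect relators, and insert the inverse of this relator in the word for $\theta$. Now $\theta$ has the constant response $\bar e_\theta$.

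Let $\theta_j=2^{1-j}\partial_i$. The translation $\theta_0$ commutes with $g\in\mathcal K$ and preserves all errors, so the commutator has response $g^*\bar e_{\theta_0}-\bar e_{\theta_0}$. The means of these add up to $-14\bar e_{\theta_0}$. Also $2\bar e_{\theta_{l+1}}-\bar e_{\theta_l}$ is the response of a relator. Hence so is
$$\bar e_{\theta_j}=2^{-j}\bar e_{\theta_0}+\sum_{l<j}2^{l-j}(2\bar e_{\theta_{l+1}}-\bar e_{\theta_l}),$$
and we can cancel it. Using $j\leq\log^2K$, we spell every bounded translation by a mild word with negligible response.

\emph{Step 3: the other letters.} Let $V$ be one of the fields $\cos(2\pi x_i)\partial_j$, $\sin(2\pi x_i)\partial_j$, and let $\ww_1$ be their span. For a suitable letter $a$ and a constant $\zeta$,
$$V=n^{-3}\sum_{\theta\in T_n}\re\big(\zeta E(x_i(\theta))\big)\,(a\theta)^*\partial_i .$$
The flow of $(a\theta)^*\partial_i$ is a conjugate of a translation by $a\theta$. By Steps 1 and 2, the error affects it only by replacing $a$ with $a\exp(se_a)$. Since the weights select first harmonics, the resulting variation of $V$ lies in $\ww_1$, up to a negligible term. These variations together form an element of the fixed finite dimensional space $\mathcal E=\operatorname{End}\ww_1$.

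By \eqref{eq:bracket}, the fields $V$ and $\partial_i$ generate the Lie algebra $\ww$ of trigonometric polynomial fields on $\RR^3/\ZZ^3$. Its complexification is the Witt algebra, which is simple and has only inner derivations \cite{DZ}. A Lie polynomial $\pP$ in the generators has a value $\pP(V)\in\ww$ and a differential $d\pP\in\mathcal E^*\otimes\ww$, the $\partial_i$ being kept fixed. The differentials of the polynomials with value zero form a $\ww$-submodule. By simplicity and Schur's lemma it equals $\mathcal E_0^\perp\otimes\ww$ for a subspace $\mathcal E_0\subset\mathcal E$.

Each $\dot V\in\mathcal E_0$ extends to a derivation of $\ww$ killing the $\partial_i$. This derivation is the bracket with a constant field $c(\dot V)$. Extend $c$ linearly to $\mathcal E$. For any $\pP$, the difference $d\pP-[c(\cdot),\pP(V)]$ vanishes on $\mathcal E_0$, so we can remove it by adding a polynomial with value zero. Thus each $V$ is the value of a fixed polynomial $\pP_V$ with $d\pP_V=[c(\cdot),V]$.

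Let $d=\deg\pP_V$. Apply Lemma \ref{lem:product} to $n^{-d}\pP_V$, regarded as a polynomial in the generators divided by $n$, and then to the sums above. The formulas remain valid for the perturbed fields when $|s|\leq K^{-C}$. Their errors are negligible and have polynomially bounded second derivative in $s$, so the first derivative is negligible too. Repeating $O(n^d)$ times, we spell $\exp(rV)$, for any fixed $r$, by a mild word whose response is the coboundary of one constant field, the same for all $V$ and $r$. Add this constant to $v$; it does not affect translations.

The $g_{\nu,a}^{\pm1}$ in \eqref{eq:comm} are products of such flows and translations. For each letter $a'$, arrange the four corresponding words as in \eqref{eq:comm} if $a'=a$, and so that they cancel otherwise. The concatenation over $a'$ is $\hat a$, and its length does not depend on $a$. Each of the boundedly many operations above multiplied lengths by a fixed power of $n$.
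\end{proof}

We also need to correct slowly modulated errors.

\begin{lemma}\label{lem:modulated}
There are mild words $\check a$ of length $K^{o(1)}$, spelling the letters $a$, with the following property. Let $e=E(\kappa\cdot x)u$, where $|\kappa|\leq1/K$, $\|u\|_0\leq1$, and $u$ consists of $\Lambda$-periodic trigonometric polynomials of degree $\leq\exp\sqrt{\log K}$. Then $\Delta_{\check a}(e)\approx v-a^*v$ for all $a$, where $v$ has frequency $\leq1$ and $E(-\kappa\cdot x)v$ is $\Lambda$-periodic.
\end{lemma}
\begin{proof}
Let $v_0$ be the field given by Lemma \ref{lem:correct} for $u$ and a small $\alpha$, and put $v=E(\kappa\cdot x)v_0$. Since the prefixes are mild,
$$\Delta_{\hat a}(e)=v-a^*v+E(\kappa\cdot x)u'_a,$$
where $u'$ is periodic and $K^{1/2}u'$ is mild. Up to a negligible term, $u'$ has degree $\leq K^\alpha$. So we may iterate the substitution $a\mapsto\hat a$. After $j$ iterations the length is at most $K^{Cj\alpha}$ and the remainder is $K^{-j/2}$ times a mild field. Take $\alpha=j^{-2}$ and let $j\to\infty$ slowly.
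\end{proof}

\section{Words of high frequency and small distortion}\label{s:high}

In this section the coordinates are called $y$. Fix $c\in\{1,2,3\}$ and write $y=(z,y_c)$, $z\in\RR^2$. A word is \emph{$(c,R)$-regular} if its prefixes satisfy
$$|\partial^\beta b|\leq K^{o(1)}R^{|\beta|-\beta_c}\quad(\beta\neq0),\qquad
|\partial^\beta(Db)^{-1}|\leq C_\beta K^CR^{|\beta|-\beta_c}.$$
Thus high frequencies are allowed only in $z$. These bounds survive composition on the left with a mild map. They also survive composition on the right with a translation, or with a map which is mild in the coordinates $(Rz,y_c)$.

A map $b$ of the $z$-plane has \emph{order $R$} if $|D^sb|\leq C_sR^s$ for $s\geq1$. Orders multiply under composition. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:rough}
There is $\gamma\in(0,\epsilon]$ such that, for large $K$, there exist $k^0\in\ZZ^2$ with $|k^0|\leq\lambda$, and a word of length $\leq\lambda$ in bounded translations and shears $\exp(r\cos(2\pi z_i)\partial_j)$, $|r|\leq1$, $i\neq j$, with these properties.
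\begin{enumerate}
\item The prefixes have order $\lambda$ and Lipschitz constant at most $K^{-\gamma}|k^0|$.
\item For some component $b^j$ of the value $b$, the Fourier coefficient of $E(b^j)$ at $k^0$ has modulus at least $1/\lambda$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:harmonic}
Let $\phi=\re(\zeta E(k\cdot z))$, with $k\in\ZZ^2$, $|k|\leq K^C$ and $|\zeta|\leq\lambda^{-2}$. Then $\exp(\phi\partial_c)$ is spelled by a short $(c,\lambda^2(1+|k|))$-regular word in $\aA$ whose prefixes have Lipschitz constant at most $K^{o(1)}(\lambda^2+K^{-\gamma}|k|)$.
\end{lemma}
\begin{proof}
We may assume $k\neq0$. Averaging over a grid of mesh about $\lambda^{-2}$ expresses $E(k^0\cdot z)$, up to a negligible error, as a combination of translates of $E(b^j)$. The coefficients have total size at most $\lambda$.

Fix a partition of unity $\chi_1+\chi_2=1$ on the circle, and smooth periodic functions $\varphi_i,\psi_i$ such that $\varphi_i(s)\equiv s\bmod1$ on the support of $\chi_i$, and $\chi_i=2\cos2\pi\psi_i$. For $l\in\ZZ^2$ with $l_1\neq0$, and $n\in\ZZ$, we have the exact identity
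$$E(l\cdot z+nz_2)=\sum_{i,\pm}E(l\cdot U_{i,\pm}z),\qquad
U_{i,\pm}z=\Big(z_1+\frac{(n\varphi_i\pm\psi_i)(z_2)}{l_1},\,z_2\Big).$$
The shears $U_{i,\pm}$ have order $1+|n/l_1|$, and each is a product of $O(1+|n/l_1|)$ accessible shears. The same holds with the coordinates exchanged.

Starting at $k^0$, change the coordinates alternately, multiplying the size by at most $\lambda$ each time, until the size $\max(|k|,|k^0|)$ is reached. Three more steps lead to $k$. The number of steps is bounded, and the product of the orders is at most $C\max(|k|/|k^0|,|k^0|)$. Hence
$$\phi\approx\sum_i\re\big(\zeta_iE(z_j\circ g_i)\big),\qquad\sum|\zeta_i|\leq1,$$
with $\lambda^{O(1)}$ terms. Each $g_i$ consists of these shears, followed by a translation and by $b$. For each $i$ in turn apply $g_i$, then $\exp(\re(\zeta_iE(z_j))\partial_c)$, and then undo $g_i$. The prefixes have the form $(g(z),y_c+\phi'(z))$, where $g$ is an area preserving prefix of some $g_i$ and $\phi'$ is a partial sum. They satisfy the stated bounds. Spelling the factors by Lemma \ref{lem:access} composes them on the left with mild maps.
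\end{proof}

\begin{lemma}\label{lem:small}
Let $K\leq Z\leq K^C$. Let $Y$ be a real vector field with $K^{o(1)}$ Fourier modes $k\in\ZZ^3$, satisfying $|k|\leq K^{o(1)}Z$ and $|k_c|\leq K^{o(1)}$, and with coefficients at most $Z^{-3}$. Then $\exp Y$ is spelled by a short $(c,\lambda^3Z)$-regular word whose prefixes have Lipschitz constant at most $K^{-\gamma+o(1)}Z$.
\end{lemma}
\begin{proof}
For harmonics $\phi(z)$ and $g(y_c)$, and $j\neq c$, we have
\begin{gather*}
[\phi\partial_c,g\partial_c]=\phi g'\partial_c,\qquad
[\phi\partial_c,g\partial_j]=\phi g'\partial_j-g(\partial_j\phi)\partial_c,\\
[E(y_c)\partial_c,\phi E(-y_c)\partial_j]=-2\pi i\,\phi\partial_j.
\end{gather*}
Together with the fields $\phi\partial_c$, these give all modes of $Y$. Take real and imaginary parts, and replace each bracket by finite differences, with step $\lambda^{-3}$ and slowly increasing order, along the flow of its first entry. Then $Y$ is, up to a negligible error, a sum of $\lambda^{O(1)}$ fields of the form $\phi\partial_c$ or $b^*V$. Here $V$ is a small mild field depending only on $y_c$, and $b$ is a map from Lemma \ref{lem:harmonic}, possibly composed with a bounded element of $P_c$. The sizes of these fields add up to at most $Z^{-2}\lambda^{O(1)}$.

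Apply Lemma \ref{lem:product} with $R=\lambda^3Z$. The partial products are $C^1$-close to the identity and mild in the coordinates $(Rz,y_c)$. Spell the flow of $b^*V$ as $b^{-1}\exp(sV)b$, reversing the word for $b$ to obtain $b^{-1}$. Every prefix is then a partial product, followed by a prefix of a word for some $b$ or $\exp(\phi\partial_c)$, followed by a mild map. This gives both bounds.
\end{proof}

The last lemma of this section will be used to print tapes.

\begin{lemma}\label{lem:pen}
\begin{enumerate}
\item Let $\phi,\chi$ be mild functions of $Rz$ with values in $[-1,1]$, such that $\chi\in\{0,1\}$ on the support of $\phi$. Then $\exp(\chi\phi\partial_c)$ is spelled by a word of length $K^{o(1)}$ in the maps $\exp(r\phi\partial_c)$ with $|r|\leq1$, the maps $\exp(\pm\frac12\chi\partial_c)$, and bounded elements of $P_c$. The formula does not depend on $\phi,\chi$, and the prefixes are mild in $(Rz,y_c)$.
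\item Let $\varpi$ be the indicator function of an arc of $\RR/\ZZ$, smoothed by a fixed mollifier at scale $1/n$, where $n\leq K^C$ is a power of two. If $0<|k|\leq K^C$ and $|r|\leq1$, then $\exp(r\varpi(k\cdot z)\partial_c)$ is spelled by a short $(c,\lambda^{O(1)}n|k|)$-regular word.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $V=\cos(2\pi y_c)\partial_c$ and $J=\exp(\frac12\chi\partial_c)$. A half translation reverses $V$, so
$$\exp(r\phi V)\,J^{-1}\exp(-r\phi V)\,J=\exp(2r\chi\phi V).$$
Each of $V,\partial_c$ is a linear combination of $P_c$-conjugates of the other. Convert between their flows by Lemma \ref{lem:product}, applied for fixed $z$ with $K^{o(1)}$ small steps.

(2) For $\chi$ supported in $(-\frac12,\frac12)$, let $\chi_m$ be the $1$-periodization of $\chi(m\,\cdot)$. Telescoping over dyadic scales writes $\varpi$ as a function with bounded derivatives plus $O(\log K)$ translates of functions $\pm\chi_m$, with $\chi$ fixed and $m\leq n$ a power of two. If $m\leq\lambda$, use the Fourier series and Lemma \ref{lem:harmonic}, repeating each word $O(\lambda^2)$ times. Otherwise write $m=m_1m_2$ with $\lambda/2<m_1\leq\lambda$. Then
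$$\chi_m(s)=\chi^0_{m_1}(s)\,\chi_{m_2}(m_1s),$$
where $\chi^0$ is a bump equal to $1$ on $[-\frac14,\frac14]$. The first factor is $0$ or $1$ on the support of the second. Apply (1) and repeat. The recursion has bounded depth, so it multiplies lengths by $K^{o(1)}$.
\end{proof}

\section{Renormalization}\label{s:ren}

A \emph{clock} is a tuple $(\Lambda',\Lambda'',\tau,q,S,N)$ of the following kind. The lattices $\Lambda'\subset\Lambda''$ and the linear form $\tau$ satisfy $\tau(\Lambda'')=\frac1q\ZZ$ and $\Lambda'=\Lambda''\cap\tau^{-1}(\ZZ)$. The translation $S\in\Lambda''$ increases $\tau$ by $1/q$, and $N$ divides $q$. The $i$-th \emph{cell} is $\{i\leq N\tau\leq i+1\}$.

Consider a word $a_{N-1}\cdots a_0$, with prefixes $b_i$ and value $g$, whose letters commute with $\Lambda''$. Suppose that each letter $a$ comes with a diffeomorphism $\Phi_a$, commuting with $\Lambda''\cap\ker\tau$, equal to $\Id$ for $N\tau\leq\frac16$ and to $a$ for $N\tau\geq\frac56$. Put $\Phi_i=S^{iq/N}\Phi_{a_i}S^{-iq/N}$ and define, on the $i$-th cell,
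$$f=\Phi_iS\Phi_i^{-1},\qquad\Phi=\Phi_ib_i.$$
In our applications $q\leq K^C$, the form $N\tau$ has bounded coefficients, the maps $S,\Phi_a,b_i$ change $N\tau$ by $o(1)$, and $\tau\circ f-\tau\geq1/2q$. So the pieces fit together. They extend to diffeomorphisms of $\RR^3$ such that $f$ commutes with $\Lambda'$ and
\begin{equation}\label{eq:Phi}
f\Phi=\Phi S,\qquad\Phi S^q=S^q\Phi g.
\end{equation}
We say that $f$ \emph{runs} the word.

Let $\vartheta=\vartheta_0(N\tau)$, where $\vartheta_0$ is a fixed function rising from $0$ to $1$ in $[-\frac1{10},\frac1{10}]$. For $f'$ commuting with $\Lambda'$ and sufficiently $C^1$-close to $f$, put
$$h(x)=\sum_{j\in\ZZ}\big(\vartheta(f'^jx)-\vartheta(f'^{j-1}x)\big)\,S^{-j}f'^jx .$$
The weights add up to $1$, so $hf'=Sh$. The map $h$ commutes with $\Lambda''\cap\ker\tau$ and is $C^1$-close to the identity near $\tau=0$. Hence it is a diffeomorphism. The \emph{renormalization}
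$$\rR f'=hS^{-q}h^{-1}S^q$$
commutes with $\Lambda''$ and depends continuously on $f'$ in the $C^\infty$ topology. For $f'=f$ we have $h=\Phi^{-1}$ and $\rR f=g$.

Let $\omega_i=\vartheta_0(N\tau-i)-\vartheta_0(N\tau-i-1)$. For a $\Lambda'$-periodic field $u$ define
\begin{equation}\label{eq:L}
\lL u=\sum_{i=0}^{N-1}b_i^*e_i,\qquad e_i=\sum_{j\in\ZZ}(S^j)^*\Phi_i^*(\omega_iu).
\end{equation}
Equivalently, $\lL u=\sum_j(S^j)^*\Phi^*((\vartheta-\vartheta\circ S^{-q})u)$. By \eqref{eq:Phi}, coboundaries go to coboundaries:
\begin{equation}\label{eq:cob}
\lL(v-f^*v)=v'-g^*v',\qquad v'=\sum_j(S^j)^*\big((\vartheta-\vartheta\circ S^{-1})v\big).
\end{equation}

In the next lemma the source of $\Phi$, on which $g$ acts, may be given dilated linear coordinates. Norms on that side refer to them.

\begin{lemma}\label{lem:ren}
Suppose that $f$ and $g$ are mild up to translations. On $\{|\tau|\leq2\}$, suppose that $|D\Phi|\leq\theta$, $|D^s\Phi|\leq C_sR^s$ for $s\geq1$, and $(D\Phi)^{-1}$ has frequency $\leq R$, where $1/R\leq\theta\leq R\leq K$. Let $f^\circ\approx f$ and $f'=f^\circ\circ(\Id+u)$, with $\|u\|_1\leq K^{-C}$ for a large enough $C$. Write $\rR f'=\rR f^\circ\circ(\Id+u')$. Then:
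\begin{enumerate}
\item $\|u'\|_s\leq C_sK^C(\theta^s\|u\|_s+R^{3s}\|u\|_0)$.
\item $\|u'-\lL u\|_0\leq(K^C\|u\|_1+O(K^{-A}))\|u\|_0$ for every $A$.
\item To each $\psi$ commuting with $\Lambda''$, with $\|\psi-\Id\|_1\leq K^{-C}$, there corresponds $\psi^\flat$ commuting with $\Lambda'$ such that
\begin{align*}
\|\psi^\flat-\Id\|_s&\leq K^{C_s}(\|\psi-\Id\|_s+\|u\|_s),\\
\|f'\psi^\flat-\psi^\flat f^\circ\|_0&\leq K^C\|(\rR f')\psi-\psi(\rR f^\circ)\|_0 .
\end{align*}
\item If a diffeomorphism commuting with $\Lambda''$ conjugates $\rR f^\circ$ to $\rR f'$, then one commuting with $\Lambda'$ conjugates $f^\circ$ to $f'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $f^\circ=f$. We have $|D^i\Phi|\leq C_i\theta R^{3(i-1)}$ for all $i\geq1$. The chain rule and interpolation give
$$\|D^s(u\circ\Phi)\|_0\leq C_s\sum_{j\leq s}\theta^jR^{3(s-j)}\|D^ju\|_0\leq C_s(\theta^s\|u\|_s+R^{3s}\|u\|_0).$$
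Put $\tilde f=\Phi^{-1}f'\Phi=S\circ(\Id+\tilde u)$. Then $\Phi(x+\tilde u)=\Phi(x)+u(\Phi x)$, that is, $\tilde u=\Phi^*u+Q(x,\tilde u)$ with $Q$ vanishing to second order in $\tilde u$. After dilating the source by $R^3$, the functions $Q$ and $(D\Phi)^{-1}$ have $C^s$ norms at most $C_sK^C$. So $\tilde u$ obeys the bound in (1), by the usual tame estimates for products, compositions and inverses \cite{H}. The same estimates apply to $S^{-j}\tilde f^j-\Id$ for $|j|\leq Cq$, since $q\|\tilde u\|_1$ is small. They then apply to
$$\tilde h=h\Phi=\sum_j(\vartheta\tilde f^j-\vartheta\tilde f^{j-1})S^{-j}\tilde f^j,\qquad
\rR f'=\tilde h\,g\,S^{-q}\tilde h^{-1}S^q .$$
This proves (1). Up to errors $K^C\|u\|_0\|u\|_1$ we have $\tilde h=\Id+\eta$ and $u'=g^*\eta-(S^q)^*\eta$, where
$$\eta=\sum_{j\geq0}(S^j)^*\Phi^*((1-\vartheta)u)-\sum_{j<0}(S^j)^*\Phi^*(\vartheta u).$$
By \eqref{eq:Phi}, $g^*\eta-(S^q)^*\eta=\lL u$, which proves (2). For general $f^\circ$, subtract the same formulas written for $f^\circ$. This changes the coefficients in the estimates only negligibly.

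Let $h^\circ$ correspond to $f^\circ$, and put $\bar\psi=h^{-1}\psi h^\circ$. Then $f'\bar\psi=\bar\psi f^\circ$ and
$$S^{-q}\bar\psi S^q=h^{-1}(\rR f')\psi(\rR f^\circ)^{-1}h^\circ .$$
This gives (4). For (3), patch the maps $S^{qj}\bar\psi S^{-qj}$ using the partition of unity formed by the translates of $\vartheta-\vartheta\circ S^{-q}$.
\end{proof}

\section{The diffeomorphisms $f_n$}\label{s:maps}

\subsection{Switches}
Choose distinct rationals $\beta_a\in(0,1)$, $a\in\aA$, and let $I=\{0\}\cup\{\beta_a\}$. An \emph{expression} $\Gamma(B)$ is a finite product of factors $g$ and $B^{-1}gB$, where the constants $g$ are fixed products of $\ZZ^3$-periodic flows and $B$ is a variable diffeomorphism. It is \emph{stationary} at $\beta$ if its derivative with respect to $B$ vanishes at $B=\exp(\beta\partial_1)$, in the direction of every vector field.

\begin{lemma}\label{lem:switch}
There are expressions $\Gamma_1,\Gamma_2$, stationary at every $\beta\in I$, such that $\Gamma_\nu$ has value $\Id$ at $0$ and $g_{\nu,a}$ at $\beta_a$. Their constants are given by elementary formulas.
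\end{lemma}
\begin{proof}
Call $g$ switchable if, for each $a$, some expression stationary on $I$ has value $g$ at $\beta_a$ and $\Id$ on the rest of $I$. Switchable maps form a group, invariant under conjugation by constants.

The expressions with constants in $P_1'$ form the perfect group $\mathfrak F=P_1'*P_1'$. Let $N_\beta$ be the kernel of evaluation at $\beta$. For $\beta'\neq\beta$, the image of $N_{\beta'}$ in $\mathfrak F/N_\beta=P_1'$ is normal and not central, so $N_\beta N_{\beta'}=\mathfrak F$. The quotient of $\mathfrak F$ by $[N_\beta,N_\beta][N_{\beta'},N_{\beta'}]$ is then solvable and perfect, hence trivial. If two normal subgroups map onto a perfect quotient, so does their commutator, and therefore their intersection. It follows that
$$\mathfrak F\longrightarrow\prod_{\beta\in I}\mathfrak F/[N_\beta,N_\beta]$$
is onto. Elements of $[N_\beta,N_\beta]$ are stationary at $\beta$. So all elements of $P_1'$ are switchable.

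Let $j\neq1$, let $V$ be a nilpotent element of the Lie algebra of $P_j$, and let $\phi$ be $\cos2\pi x_1$ or $\sin2\pi x_1$. A commutator with a half translation shows that $\exp(\phi V)$ is switchable. Choose $H$ in the same Lie algebra with $\exp(sH)^*V=e^sV$. Conjugation by $\exp(\log(2+\phi)H)$ turns $\phi V$ into $(2\phi+\phi^2)V$. So $\exp(\phi^2V)$ is switchable, and multiplying over the two choices of $\phi$, so is $\exp V$. This gives $P_j'$. Commutators with half translations now give $\sigma_{ij}^{\pm1/2}$.
\end{proof}

\subsection{The map $F$ that runs a word}
Fix the words $\hat a$ of Lemma \ref{lem:correct} with $R=\lambda^{20}$. They are short, of length $\ell$. Put $N=K^3\ell$. Let $L$ be a large multiple of $N$, to be specified shortly, and put
$$t=(x_2+x_3)/L,\qquad\Lambda_1=\Lambda\cap t^{-1}(\ZZ),\qquad S_2=\exp\partial_2.$$
Then $(\Lambda_1,\Lambda,t,L,S_2,N)$ is a clock, which we call the \emph{second} one.

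Fix $1$-periodic functions $\psi_1,\psi_2$ with values in $[0,1]$. The function $\psi_1$ rises from $0$ to $1$ in $[0.2,0.3]$ and falls back in $[0.6,0.7]$. The function $\psi_2$ rises in $[0.4,0.5]$ and falls in $[0.75,0.8]$. Elsewhere they are locally constant. Given a word $w=a_{N-1}\cdots a_0$ in $\aA$, define $1$-periodic functions by $T_\nu(t)=\beta_{a_i}\psi_\nu(Nt)$ on the $i$-th cell. Put $B_\nu=\exp(T_\nu(t)\partial/\partial x_1)$, $\Gamma_\nu=\Gamma_\nu(B_\nu)$, and
\begin{equation}\label{eq:F}
F=\Gamma_1S_2\Gamma_1^{-1}\,S_2^{-1}\,\Gamma_2S_2\Gamma_2^{-1}.
\end{equation}
Near the region where $\psi_\nu$ varies we have $F=\Gamma_\nu S_2\Gamma_\nu^{-1}$, and elsewhere $F=S_2$. So $F$ runs $w$, if we let $\Phi_a$ be successively
$$\Id,\qquad\Gamma_1,\qquad\Gamma_2\,g_{1,a},\qquad\Gamma_1\,g_{1,a}^{-1}g_{2,a}g_{1,a},\qquad\Gamma_2\,a,\qquad a$$
as $Nt$ crosses a cell with letter $a$. These $\Phi_a$ and their inverses have bounded derivatives.

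\subsection{The map $f$ that computes $F$}
Spell each constant in \eqref{eq:F}, including $S_2^{\pm1}$, by Lemma \ref{lem:access}, and then replace each letter $a$ by $\check a$. This gives a mild word $\mathbf h$ spelling $F$, in the letters $B_\nu^{-1}aB_\nu$, where $\nu=0,1,2$ and $B_0=\Id$. As a sequence of pairs $(\nu,a)$, it depends neither on $w$ nor on $L$. Let $\mu\leq K^{o(1)}$ be its length. Now put
$$L=K^{20}\ell\mu,\qquad M=K^2,\qquad Z_2=LM,\qquad Z_3=L(M+1),$$
and let $Z=Z_1$ be the least prime greater than $Z_3$. Introduce coordinates $y_i=x_i/Z_i$, and let $\Lambda_0$ be the lattice $\{y\in\Lambda\}$. Put
$$\tau=My_1+y_2+y_3,\qquad q=Z_1LM(M+1),$$
and note that $t=My_2+(M+1)y_3$.

If $x\in\Lambda_1$, then $My_1$ and $y_2+y_3$ have the coprime denominators $Z_1$ and $LM(M+1)$. If also $\tau\in\ZZ$, both are integers, and together with $t\in\ZZ$ this gives $y\in\Lambda$. So $\Lambda_0=\Lambda_1\cap\tau^{-1}(\ZZ)$. Comparing indices, $\tau(\Lambda_1)=\tau(\Lambda)=\frac1q\ZZ$. Choose $S_1\in\Lambda_1$ with $\tau(S_1)=1/q$. Then $(\Lambda_0,\Lambda_1,\tau,q,S_1,\mu)$ is the \emph{first} clock.

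For $a\in\aA$ fix a path $a_s$ from $\Id$ to $a$, inside $P_j$ or along the flow of the shear, constant for $s\leq\frac15$ and for $s\geq\frac45$. To the letter $B_\nu^{-1}aB_\nu$ attach the conjugate by $B_\nu$ of the map $x\mapsto a_{\mu\tau(x)}(x)$. Let $f(K,w)$ be the map which runs $\mathbf h$ on the first clock. In the coordinates $y$ it is a diffeomorphism of $T^3$. It commutes with $y\mapsto y+(1,0,0)$, since this translation preserves $t$, $\tau$ and $x$ modulo integers.

Collecting the cells according to $\nu$, and to the variable $x_j$ on which $a-\Id$ depends, we get
\begin{equation}\label{eq:factor}
f(K,w)=S_1\,H_0\,(B_1^{-1}H_1B_1)\,(B_2^{-1}H_2B_2),\qquad H_\nu=H_{\nu1}H_{\nu2}H_{\nu3}.
\end{equation}
The maps $H_{\nu j}$ do not depend on $w$. In the coordinates $x$, $q(H_{\nu j}-\Id)$ is a mild periodic function of $(\tau,x_j)$. Truncating the formal logarithm and then the Fourier series gives $H_{\nu j}\approx\exp Y$, where $Y$ has modes $m\tau+lx_j$ with $|m|,|l|\leq K^{o(1)}$. In the coordinates $y$ its coefficients are at most $K^{o(1)}/qZ\leq Z^{-3}$. So Lemma \ref{lem:small} applies to $H_{\nu j}$, with any $c\notin\{1,j\}$.

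\subsection{Tapes and programs}
Let $p$ be a large integer, and let $\mathsf A$ be a cellular automaton of radius one on the symbols $\{0,1\}^p$. Both are chosen in the next subsection. A \emph{label} is a triple $(r,b,\pm)$ with $1\leq r\leq6$ and $1\leq b\leq p$. A symbol has a \emph{work part} and a \emph{program part}. The latter occupies $O(\log p)$ bits and consists of four fields:
\begin{itemize}
\item a marker bit;
\item a \emph{main} field, holding a letter of $\aA$ or a label;
\item a \emph{routine} field, holding a label and two letters $a^0,a^1$;
\item a \emph{substitution} field, holding a map $\aA\to\aA$.
\end{itemize}
In the zero symbol all letters are $\Id$. A \emph{tape of size $K$} is a sequence of symbols $D=(D_i)_{i\in\ZZ/K}$ with two properties. Only $D_0$ is marked. The substitution field of $D_h$ sends $a$ to the $h$-th letter of $\hat a$ if $0\leq h<\ell$, and is zero otherwise. The program parts of $D$ form its \emph{program}.

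For $0\leq i,j,l<K$ define a letter $a_{ijl}$ as follows.
\begin{itemize}
\item If the main field of $D_i$ is a letter and $j=l=0$, take that letter.
\item If it is a label $(r,b,\pm)$, and the routine field of $D_l$ has the same label, take $a^0$ or $a^1$ from that field, according to the $b$-th bit of $\mathsf A(D)_j$.
\item In all other cases take $\Id$.
\end{itemize}
Let $w(D)$ be the word of length $N$ which applies the $\hat a_{ijl}$ in lexicographic order. Thus a label in the main field runs a routine once for each symbol of the updated tape. The letter of $w(D)$ in position $((iK+j)K+l)\ell+h$ is a fixed function of six arguments:
\begin{equation}\label{eq:six}
D_i,\quad D_{j-1},\quad D_j,\quad D_{j+1},\quad D_l,\quad\text{the substitution field of }D_h .
\end{equation}

\begin{lemma}\label{lem:program}
For $K'\in\{K,2K\}$ there is a program $\Pi_{K,K'}$, supported in the first $\lambda^{O(1)}$ positions, with the following property. Suppose that a tape $D$ of size $K$ has this program, and that $\mathsf A(D)$, extended by zeros, is a tape $D'$ of size $K'$. Then $w(D)$ splits into blocks spelling the factors $S_1$ (modulo $\Lambda$), $H_{\nu j}$, $B_\nu^{\pm1}$ of $f(K',w(D'))$, written in its coordinates $y$.

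The blocks for $B_\nu^{\pm1}$ are $(1,K^6)$-regular. The others are $(c,\lambda^3Z)$-regular with $c\in\{2,3\}$. All have prefixes with Lipschitz constant at most $K^{-\gamma+o(1)}Z$. Here $Z=Z(K')$.
\end{lemma}
\begin{proof}
In this proof $t,N,T_\nu$ refer to $K'$ and $w(D')$. Write words for $S_1$ and $H_{\nu j}$ directly in the main fields, using Lemmas \ref{lem:access} and \ref{lem:small}.

The $r$-th index in \eqref{eq:six} is a function of $t$. It vanishes exactly when $K'^dt$ lies in a certain arc, for some $0\leq d\leq3$, and it increases by one when $t$ increases by a certain $\delta_r$. Let $\varpi_r(t)$ be the indicator function of its zero set, smoothed as in Lemma \ref{lem:pen} at a scale of about $1/100N$ in $t$. Put
$$\chi_{r,b}(t)=\sum_{0\leq j<K}(\text{$b$-th bit of }D_j')\;\varpi_r(t-j\delta_r),$$
using for $r=6$ only the bits of the substitution field. On the support of $\psi_\nu(Nt)$ this is the $b$-th bit of the $r$-th argument. Hence $T_\nu$ is $\psi_\nu(Nt)$ times a fixed polynomial in the $\chi_{r,b}$.

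Let $\theta$ be a small translation of $(y_2,y_3)$ decreasing $t$ by $\delta_r$. In the routine fields with label $(r,b,\pm)$ write, as letters $a^0$, a word for $\theta$. As letters $a^1$ write a word for $\theta\circ\exp(\pm\frac12\varpi_r\partial_1)$, given by Lemma \ref{lem:pen}(2). Pad with $\Id$ to equal lengths. One occurrence of this label in the main fields, followed by a word for $\theta^{-K}$, then spells $\exp(\pm\frac12\chi_{r,b}\partial_1)$.

Lemma \ref{lem:harmonic} spells the flow of $\psi_\nu(Nt)\partial_1$. Apply Lemma \ref{lem:pen}(1) once for each factor of each monomial of $T_\nu$. This yields a short sequence of letters and labels, independent of $D'$, which spells $B_\nu^{\pm1}$. Its prefixes are regular with $R=\lambda^{O(1)}NM\leq K^6$. Finally, the substitution $a\mapsto\hat a$ only composes prefixes on the left with mild maps.
\end{proof}

\begin{lemma}\label{lem:compute}
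The programs can be chosen so that a Turing machine computes $\Pi_{K,K'}$ from $(K,K')$ in space $\lambda^{O(1)}$.
\end{lemma}
\begin{proof}
The programs are assembled from short words: the $\hat a$ and $\check a$, those given by Lemmas \ref{lem:access} and \ref{lem:harmonic}--\ref{lem:pen}, and the word $\mathbf h$ formed from them. We choose these in the order in which they were used. None depends on a tape, since Lemma \ref{lem:pen}(1) is a statement about $P_c$-valued functions of two real variables $(\phi,\chi)$.

What we ask of each word is an explicit list of conditions $Q_1,Q_2,\dots$, each of which must hold for all large $K$. For instance, in $Q_s$ ``negligible'' becomes $\|u\|_s\leq K^{-s}$, ``mild'' becomes $\|u\|_s\leq K^{1/s}$, and a constant $C_s$ becomes a factor $K$. The finitely many exponents involved are taken rational and built into the machine. Responses are tested on single Fourier modes, with $\kappa$ in a fine grid. The field $v$ is sought among trigonometric polynomials of degree $\lambda^{O(1)}$ whose coefficients have $\lambda$ digits.

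All maps in these conditions are compositions of $\lambda^{O(1)}$ elementary maps and their inverses. So, for $s\leq\log\log K$, a search through a grid of mesh $2^{-\lambda^{O(1)}}$ distinguishes $Q_s$ from its failure by a factor $2$, in space $\lambda^{O(1)}$. The machine tries all words of the allowed length and keeps the first that passes the longest initial segment of these tests. We have proved that words passing any given number of tests exist for large $K$. Therefore the selected words have all the required asymptotic properties.
\end{proof}

\subsection{The sequence of tapes}
Let the work part of a symbol hold one position of a universal Turing machine, two spare program parts, and a state of a firing squad automaton. The latter is a finite rule of radius one by which a signal at one end of a marked segment makes all its positions enter a given state, for the first time, simultaneously \cite{W}.

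The rule $\mathsf A$ runs the Turing machine, which may write in the spare parts, mark a segment and start the firing squad. When the segment fires, each of its positions copies its first spare part to its program part, and in the next step it copies the second one. Then the Turing machine resumes. Program parts never change otherwise. All this requires $O(\log p)$ bits per symbol, so we can fix $p$ for which it fits. The rule $\mathsf A$ does not depend on the instructions given to the universal machine. Hence those instructions may depend on $p$ and $\mathsf A$.

We give it the following ones. Starting with a stored number $K$, compute $\Pi_{K,2K}$ and $\Pi_{2K,2K}$ in the spare parts. Fire a segment containing them and the current program, double $K$, and repeat. By Lemma \ref{lem:compute} this stays within the first $\sqrt K$ positions. Start with a large $K_0$ and the program $\Pi_{K_0,K_0}$. We obtain tapes $D^n$ of sizes $K_n\to\infty$ such that
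$$K_{n+1}\in\{K_n,2K_n\},\qquad D^{n+1}=\mathsf A(D^n),\qquad D^n\text{ has program }\Pi_{K_n,K_{n+1}}.$$
Define $f_n=f(K_n,w(D^n))$.

From now on, norms at level $n$ refer to the coordinates $x$ of $f_n$, and $K=K_n$. Let $\rR_n$ be renormalization by the first clock followed by renormalization by the second. We identify the coordinates $x$ at level $n$ with the coordinates $y$ at level $n+1$, and adjust the lift by a fixed element of $\Lambda$. By Lemma \ref{lem:program},
$$\rR_nf_n\approx f_{n+1}.$$
Let $\lL_n=\lL^{(2)}\lL^{(1)}$ be the corresponding product of the operators \eqref{eq:L}.

For the first clock $\Phi$ is mild, so Lemma \ref{lem:ren} applies with $\theta=R=K^{\gamma/4}$. For the second, give the source the coordinates $x$ of level $n+1$. In these coordinates the factors of $f_{n+1}$ are mild up to translations. A prefix of $w(D^n)$ is a product of some of them followed by a prefix of a block. By Lemma \ref{lem:program}, Lemma \ref{lem:ren} applies with $\theta=K^{-\gamma/2}$ and $R=\lambda^4$.

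\section{The linearized renormalization}\label{s:linear}

\begin{lemma}\label{lem:linear}
Let $u$ be a $\Lambda_0$-periodic field at level $n$, with $\|u\|_0\leq1$, whose Fourier frequencies in the coordinates $x$ are at most $\lambda^{13}$. Then
$$\lL_{n+1}\lL_nu\approx v-f_{n+2}^*v,$$
where $v$ is a periodic field at level $n+2$, of frequency $\leq1$, depending linearly on $u$.
\end{lemma}
\begin{proof}
Linearity is obtained by choosing $v$ on the polynomially many basic Fourier modes.

\emph{Step 1: the form of $\lL_nu$.} The field $\lL^{(1)}u$ has frequency $\leq\lambda^{13}$, and so do the fields $e_i$ in \eqref{eq:L} for the second clock. Group that sum according to the blocks of Lemma \ref{lem:program}. A block contributes $G^*u_G$, up to a negligible error, where $G$ is the product of the factors of $f_{n+1}$ to the right of it in \eqref{eq:factor}. If the block is $(c,R)$-regular, then
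$$|\partial^\beta u_G|\leq C_\beta K^C\lambda^{13|\beta|}R^{|\beta|-\beta_c}.$$
From here on all notation refers to level $n+1$. Up to a negligible error, $u_G$ is a sum of polynomially many modes $U=E(k\cdot y)\xi$, with $|\xi|\leq K^C$, each of one of two types:
\begin{itemize}
\item[(H)] $|k|\leq\lambda^{18}Z$, and $|k_2|\leq K$ or $|k_3|\leq K$;
\item[(B)] $|k|\leq K^7$ and $|k_1|\leq K$.
\end{itemize}
It suffices to treat $\lL_{n+1}(G^*U)$ for one such mode.

\emph{Step 2: resonances.} By duality we can write $k\cdot y=m\tau+m't+l\cdot x$, with $m,m'\in\ZZ$, $|m|\leq q/2$ and $l\in\frac12\ZZ\times\ZZ^2$. Explicitly,
\begin{equation}\label{eq:k}
\begin{gathered}
k_1=mM+l_1Z_1,\qquad k_2=m+M(m'+Ll_2),\\
k_3=m+(M+1)(m'+Ll_3).
\end{gathered}
\end{equation}
In formula \eqref{eq:L} for the first clock we have
$$\Phi_i^*(\omega_iG^*U)=E(k\cdot y)\,\Psi(\mu\tau-i,x,Nt).$$
Here $\Psi$ depends on $i$ only through the $i$-th letter of $\mathbf h$. It has compact support in the first variable, is periodic in the others, and has frequency $\leq\lambda^{18}$. Therefore
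$$e_i=E(k\cdot y)\sum_jE(jm/q)\,\Psi(\mu\tau-i+j\mu/q,x,Nt).$$
By Poisson summation this is negligible if $|m|>K$. So assume $|m|\leq K$, and put $u_1=\lL^{(1)}(G^*U)$.

\emph{Step 3: type (H).} Since $M>2K$, \eqref{eq:k} shows that $L$ divides $m'$. So $U$ is invariant under $\Lambda\cap\ker\tau$. As $\tau(\Lambda)=\tau(\Lambda_1)$, this lattice contains a translation congruent to $S_2$ modulo $\Lambda_1$. That translation preserves every ingredient of $u_1$ except the functions $T_\nu$, which it shifts by $1/L$. Moreover, $u_1(x)$ depends on the $T_\nu$ only within distance $K^{o(1)}/L$ of $t(x)$. Indeed, $S_1$ preserves $t$ modulo $1$, and all other maps involved are mild.

Consequently, if two cells of the second clock carry the same letter, then a power of $S_2$ identifies the restrictions of $u_1$ to the supports of the two cutoffs $\omega_i$. So in formula \eqref{eq:L} for the second clock, $e_i$ depends only on the $i$-th letter of $w=w(D^{n+1})$. In other words $\lL^{(2)}u_1=\Delta_w(e)$, for a $\Lambda$-periodic error $e$ of frequency $\leq\lambda^{18}$. Since $w$ is a concatenation of words $\hat a$, Lemma \ref{lem:correct} shows that this is a coboundary up to a negligible error.

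\emph{Step 4: type (B).} Now \eqref{eq:k} gives $l_1=m=0$, and then $m'+Ll_2=m'+Ll_3$, because both are less than $L/2$ in modulus. So $U=E(m''t)\xi$ with $|m''|\leq K^7$, and
$$e_i\approx\frac q\mu E(m''t)\int\Psi(s,x,Nt)\,ds$$
depends only on the letter $B_\nu^{-1}aB_\nu$ in position $i$. Pushing forward by $B_\nu$, we obtain one error on $\aA$ for each $\nu=0,1,2$.

In this case $\Psi/|\xi|$ is bounded in a fixed Gevrey class, as this class is closed under composition and inversion. So its modes of degree above $\exp\sqrt{\log K}$ in $x$ are negligible, and the same holds after pushing forward. The three errors are thus, up to negligible terms, combinations of those in Lemma \ref{lem:modulated}, with $\kappa\cdot x=jt$ and $|j|\leq K^8$.

That lemma gives $\Lambda_1$-periodic fields $v_0,v_1,v_2$ of frequency $\leq1$, such that $u_1$ is, up to a negligible error, the variation of \eqref{eq:F} when each $B_\nu$ is replaced by $\exp(sv_\nu)B_\nu$. The variation of $B_0$ amounts to a conjugation of $F$ and a change of $v_1,v_2$. By stationarity, the variation of $\Gamma_\nu$ is supported near the region where $\psi_\nu$ varies. There $F=\Gamma_\nu S_2\Gamma_\nu^{-1}$, so this variation also acts on $F$ by conjugation. Hence $u_1$ is, up to a negligible error, the coboundary of a field of frequency $\leq1$. By \eqref{eq:cob}, so is $\lL^{(2)}u_1$.

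In both cases the field $v$ has frequency $\leq\lambda^{20}$ in the coordinates $y$ of level $n+2$, hence frequency $\leq1$ in its coordinates $x$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

Let $n$ be even. For $f'=f_n\circ(\Id+u)$ near $f_n$, cut off the Fourier series of $u$ smoothly at frequency $\lambda^{13}$. Let $v$ be the field which Lemma \ref{lem:linear} assigns to the low part, and put
$$\tT_nf'=(\Id+v)\circ\rR_{n+1}\rR_nf'\circ(\Id+v)^{-1}.$$
This operator is continuous in the $C^\infty$ topology, and $\tT_nf_n\approx f_{n+2}$.

\emph{Contraction.} Let $f^\circ\approx f_n$ and $f'=f^\circ\circ(\Id+u)$, with $\|u\|_1\leq K^{-C}$. Write $\tT_nf'=\tT_nf^\circ\circ(\Id+u')$. The high part of $u$ has size at most $C_s\lambda^{-13s}\|u\|_s$. So Lemmas \ref{lem:ren} and \ref{lem:linear} give, for every $A$,
\begin{align*}
\|u'\|_s&\leq C_sK^C\big(K^{-\gamma s/4}\|u\|_s+\lambda^{12s}\|u\|_0\big),\\
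\|u'\|_0&\leq C_sK^C\lambda^{-13s}\|u\|_s+\big(K^C\|u\|_1+O(K^{-A})\big)\|u\|_0 .
\end{align*}
Define $\nN_s(u)=\|u\|_0+K^{-\gamma s/8}\lambda^{-12s}\|u\|_s$. Since $\gamma\leq\epsilon$ and $K_{n+2}\leq4K_n$, there is $C_0$, independent of $s$, such that
\begin{equation}\label{eq:contract}
\nN_s(u')\leq C_s\big(K^{C_0-\gamma s/8}+K^{C_0}\|u\|_1\big)\nN_s(u)
\end{equation}
whenever $\|u\|_1\leq K^{-C_0}$. By interpolation, $\|u\|_1\leq C_sK\nN_s(u)$ for $s\geq1$. Fix $r$ with $\gamma r/8\geq C_0+1$. If $\nN_r(u)\leq K^{-C_0-2}$, the factor in \eqref{eq:contract} is at most $C_s/K$ for all $s\geq r$.

\emph{The orbit of $f_0$.} Put $f_0^*=f_0$ and $f_{n+2}^*=\tT_nf_n^*$, and write $f_n^*=f_n\circ(\Id+u_n^*)$. Taking $f^\circ=f_n$ gives
$$\nN_s(u_{n+2}^*)\leq C_sK_n^{-1}\nN_s(u_n^*)+C_{s,A}K_n^{-A}\qquad(s\geq r),$$
as long as $\nN_r(u_n^*)\leq K_n^{-C_0-2}$. The constants do not depend on the tapes or on $K_0$. Fix $K_0$ so large that the last inequality propagates by induction. Since $K_n\to\infty$, the recurrence then shows that $K_n^A\nN_s(u_n^*)$ is bounded for all $s,A$. Thus $f_n^*\approx f_n$.

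\emph{Nearby orbits.} We may now use \eqref{eq:contract} with $f^\circ=f_n^*$, and there is no additive term. Fix a large even $n_0$. For $f'$ near $f_0$, let $f_n'=f_n^*\circ(\Id+u_n)$ be its orbit under the operators $\tT_n$. By continuity, there is a neighborhood $\mathcal U$ of $f_0$ in $\Diff(T^3)$ on which this orbit is defined up to level $n_0$ and satisfies $\nN_r(u_{n_0})\leq K_{n_0}^{-C_0-2}$.

Let $f'\in\mathcal U$. From level $n_0$ on, each step multiplies $\nN_r(u_n)$ by at most $K_n^{-1/2}$. So the orbit is defined forever, and $\|u_n\|_1=O(K_n^{-A})$ for all $A$. The factor in \eqref{eq:contract} is then eventually at most $C_sK_n^{C_0-\gamma s/8}$. As $s$ is arbitrary,
\begin{equation}\label{eq:decay}
\|u_n\|_s=O\big((K_0K_1\cdots K_n)^{-A}\big)\qquad\text{for all }s,A.
\end{equation}

\emph{The conjugacy.} Start with the identity at an even level $n$, and carry it down through the levels by Lemma \ref{lem:ren}(3), undoing the conjugations $\Id+v$ on the way. At an even level $j\leq n$ we obtain a map $\psi_{j,n}$ with
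\begin{align*}
\|\psi_{j,n}-\Id\|_s&\leq\sum_{i\geq j,\ i\text{ even}}(K_j\cdots K_{i+1})^{C_s}\|u_i\|_s,\\
\|f_j'\psi_{j,n}-\psi_{j,n}f_j^*\|_0&\leq(K_j\cdots K_n)^C\|u_n\|_0 .
\end{align*}
By \eqref{eq:decay}, the $C^1$ smallness needed at each step holds for all $j\geq n_1$, where $n_1$ does not depend on $n$. The maps $\psi_{n_1,n}$ are bounded in every $C^s$ and $C^1$-close to the identity. A subsequence therefore converges to a smooth diffeomorphism, which conjugates $f_{n_1}^*$ to $f_{n_1}'$. Finitely many applications of Lemma \ref{lem:ren}(4) give a smooth diffeomorphism of $T^3$ conjugating $f_0$ to $f'$.

Since $f=f_0$ commutes with the translation by $(1,0,0)$, the theorem is proved. \qed

\appendix

\section{High frequencies with small Lipschitz constants}\label{app}

We prove Lemma \ref{lem:rough}. All maps here preserve area. Let $J$ be the rotation by a right angle; conjugation by $J$ preserves the set of allowed letters. For $\xi\neq0$ let $\mathsf P_\xi$ be the Fourier multiplier $\varphi((k-\xi)/|\xi|)$, where $\varphi$ is a bump supported in the ball of radius $10^{-3}$ and equal to $1$ near $0$. Let $s\geq10$. For $b$ which is not a translation and satisfies $\|Db-\Id\|_0\leq1/20$, put
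$$Q(b)=\max_{i,\xi}|\xi|^s\,\|\mathsf P_\xi\,b^*\partial_i\|_0 .$$
Let the maximum be attained at $W=b^*\partial_i$ and $\xi$, and put $a=\|\mathsf P_\xi W\|_0\leq C$.

\begin{lemma}\label{lem:step}
There is a product $b'$ of at most $Ca^{-C}$ flows of translates of $W$ and $J^*W$, whose partial products have derivative within $1/20$ of $\Id$, such that $Q(b')\geq(1.3|\xi|)^s/C$. The constant $C$ does not depend on $s$.
\end{lemma}
\begin{proof}
Rescale the plane so that $|\xi|=1$. By maximality, $\|\mathsf P_{\xi'}W\|_0\leq a|\xi'|^{-10}$ for $|\xi'|\geq1$, so $\|W\|_9\leq C$. The field $\mathsf P_\xi W$ has a complex Hamiltonian $H$ with spectrum within $10^{-3}$ of $\xi$. By Bernstein's inequality,
$$\|\nabla H-2\pi i\xi H\|_0\leq\|H\|_0/50 .$$
In particular $\|H\|_0$ is comparable to $a$. Let $H'$ be a translate of $H\circ J$ such that $|H|$ and $|H'|$ have a common maximum point. At that point $|\{H,H'\}|\geq a^2/C$.

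Let $V,V'$ be the Hamiltonian fields of $\re H/a$ and $\re H'/a$, and let $U=[V,V']$. Then $\|U\|_5\leq C$. The spectrum of $U$ lies in four disjoint small balls at distance $\sqrt2$ from the origin, and the part in one of them comes from $\{H,H'\}$. So $\|\mathsf P_{\xi'}\partial_iU\|_0\geq1/C$ for some $i$ and some $|\xi'|\geq1.3$. Since
$$\exp(\eta U)^*\partial_i=\partial_i-\eta\,\partial_iU+O(\eta^2),$$
the map $\exp(\eta U)$ has the required lower bound for a small fixed $\eta$. So does any map within a small fixed $C^1$ distance of it.

The field $aV$ is the convolution of $W$ with a real Schwartz kernel. Riemann sums with $Ca^{-C}$ terms therefore approximate $V$ in $C^5$ to any fixed accuracy, and likewise $V'$. The elementary product formulas for the flows of sums and brackets, with $Ca^{-C}$ steps, now approximate the path $\exp(rU)$, $0\leq r\leq\eta$, in $C^1$.
\end{proof}

Start with a small shear $b_0$ and iterate Lemma \ref{lem:step}, obtaining $b_j,Q_j,\xi_j,a_j$. Fix $s$ so large that
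$$Q_{j+1}/Q_j\geq1.2^s\max(1,1/a_j).$$
The flow of $W$ is a translation conjugated by $b_j$. So $b_j$ is the value of a word of length $l_j$, where $l_{j+1}\leq Ca_j^{-C}l_j\leq(Q_{j+1}/Q_j)^Cl_j$. Hence $l_j\leq Q_j^C$ for large $j$.

A prefix of the word for $b_{j+1}$ is a partial product followed by a prefix of the word for $b_j$, up to isometries. So the prefixes of the $j$-th word have Lipschitz constant at most $\Theta_j=1.05^{j+1}$. Since $|\xi_j|^s\geq Q_j/C$, we get $\Theta_j\leq C|\xi_j|^{1/2}$.

Subwords are $\Theta_j^2$-Lipschitz. The chain rule and induction on $m$ give $|D^mb|\leq C_m\Theta_j^m(l_j\Theta_j^2)^{m-1}$ for every prefix $b$. So the prefixes have order $Q_j^C$. From $Q_j|\xi_j|\leq C\|W\|_{s+1}$ we deduce in turn that $|\xi_j|$, $1/a_j$, $l_{j+1}$ and $Q_{j+1}$ are at most $Q_j^C$.

Write $b^1,b^2$ for the components of $b_j$. The components of $W$ are, up to sign, derivatives $\partial b^i=E(-b^i)\,\partial E(b^i)/2\pi i$. Since $\|\mathsf P_{\xi_j}W\|_0=a_j$, the modes with $|k|\geq|\xi_j|/4$ of some $E(b^i)$ have $C^1$ norm at least $Q_j^{-C}$. By the bounds on derivatives, one Fourier coefficient at some $k^0$ with $|\xi_j|/4\leq|k^0|\leq Q_j^C$ is at least $Q_j^{-C}$.

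Take the last $j$ for which all these powers $Q_j^C$ are at most $\lambda$. Since $Q_{j+1}\leq Q_j^C$, the number $|\xi_j|$ is at least a fixed positive power of $\lambda$. Hence $\Theta_j\leq K^{-\gamma}|k^0|$ for some $\gamma>0$, which proves Lemma \ref{lem:rough}.

\section{Glossary}

\begin{tabular}{ll}
$\aA$ & the finite alphabet, Section \ref{s:words}\\
$\hat a,\ \check a$ & error correcting words, Lemmas \ref{lem:correct} and \ref{lem:modulated}\\
$B_\nu,\ T_\nu$ & the shears and functions recording a word\\
$D,\ w(D)$ & a tape and the word it determines\\
$\Delta_w(e)$ & the response of $w$ to the error $e$\\
$F$ & the map running $w$ on the second clock, \eqref{eq:F}\\
$f_n$ & the map running $\mathbf h$ on the first clock, \eqref{eq:factor}\\
$\gamma$ & the exponent gained in Lemma \ref{lem:rough}\\
$\mathbf h$ & the word spelling $F$, of length $\mu$\\
$K,\ \lambda$ & the size of the tape, and $K^\epsilon$\\
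$\rR,\ \lL$ & renormalization and its linearization\\
$\tau,\ t$ & the linear forms of the first and second clocks\\
$x,\ y$ & fine and coarse coordinates, $x_i=Z_iy_i$
\end{tabular}

\end{document}
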